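\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[top=1.2in, bottom=1.2in, left=1in, right=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks

\begin{document}
\title[Total variation on unstructured meshes]{Sharp total variation bounds for finite volume schemes on unstructured meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study explicit and implicit finite volume E-schemes for nonlinear scalar conservation laws on quasi-uniform unstructured meshes. The total variation of the discrete solution, weighted by the numerical viscosity, is shown to be bounded in $L^2(0,T)$ independently of the mesh size $h$. The classical estimate for this quantity is of order $h^{-1/2}$. For the Lax--Friedrichs scheme we obtain a uniform bound in $L^2(0,T;BV)$. The exponent $2$ is sharp: in three or more dimensions the bound fails in $L^p(0,T;BV)$ for every $p>2$, and in two dimensions it fails in $L^\infty(0,T;BV)$. The upper bound comes from an energy estimate in which the numerical dissipation absorbs the consistency error.
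\end{abstract}
\maketitle

\section{Introduction}
Scalar conservation laws are basic models for two-phase flow in porous media, sedimentation and traffic. Consider the Cauchy problem
\begin{equation}\label{cl}
\begin{cases}
\partial_tu+{\rm div}\,f(t,x,u)=0,&(t,x)\in(0,T]\times\R^d,\\
u(0,x)=u_0(x),&x\in\R^d,
\end{cases}
\end{equation}
where $d\geq2$, the flux is divergence free in $x$, and $u_0$ is bounded and of bounded variation. The entropy solution \cite{Kru} remains of bounded variation. Monotone schemes on tensor product grids share this property uniformly in the mesh size \cite{CM,San}, and much of their theory rests on it.

Whether such a bound survives on unstructured meshes is a question as old as the analysis of finite volume methods. In \cite{CGH} it was replaced by a \emph{weak BV estimate}, which was developed in \cite{CCL,Vila,Cha,EGH}. Let
\[
V^n=\sum_{\sigma=K|K'}|\sigma|\,Q^n_\sigma\,|u^n_K-u^n_{K'}|
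\]
be the total variation at step $n$, with each face weighted by its numerical viscosity $Q_\sigma^n$. For a time step $\tau$, the weak estimate gives, locally in space,
\begin{equation}\label{weak}
\sum_{n\tau<T}\tau V^n\leq Ch^{-1/2}.
\end{equation}
We know of no improvement of this order for nonlinear fluxes on general meshes, even for the Lax--Friedrichs scheme; see the discussions in \cite{CMS,GHL,Rem}. In \cite{Rem}, strong bounds were proved on nonuniform Cartesian grids and other meshes were examined numerically. For the linear upwind scheme, \cite{Des} showed that the unweighted variation can blow up. The closest earlier work is \cite{MV}, where optimal estimates for that scheme were derived from its quadratic dissipation by decomposing the datum into characteristic functions. We claim no novelty for the time-integrated weighted bound in that linear case. Such a decomposition is not available for a nonlinear scheme.

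The obstacle is that an unstructured mesh has no translation invariance, so $L^1$ contraction says nothing about spatial differences. Our aim is to show that a uniform bound holds nevertheless, and to find its exact integrability in time. For every E-scheme with bounded Courant number we prove in Theorem \ref{main} that
\begin{equation}\label{goal}
\Big(\frac1T\sum_{n\tau<T}\tau\,(V^n)^2\Big)^{1/2}\leq C|u_0|_{BV},
\end{equation}
with $C$ independent of $h$ and $\tau$. Neither convexity nor genuine nonlinearity of the flux is required. If the viscosity is bounded from below, as for the Lax--Friedrichs scheme, \eqref{goal} is a bound in $L^2(0,T;BV)$.

The strategy has a parallel in the work of Chen, Hong and Ji \cite{CHJ} on stochastic Maxwell equations. They bound a first-order norm of a discrete solution by an energy identity in which the skew-adjoint operator cancels, while the squared increments generated by the scheme are retained and absorb the terms that Gronwall's lemma cannot handle. Here the skew-adjoint operator is the free transport in the kinetic formulation of \eqref{cl} from \cite{LPT}. Our energy is
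\[
\cE=\iint S\big(\rho*\one_{\{\xi<u^n\}}\big)\,\dd x\,\dd\xi,\qquad S(z)=-z\log z-(1-z)\log(1-z),
\]
where $\rho$ is a kernel of width $\ell$. Up to averaging over one step, we prove
\begin{equation}\label{idea}
\frac{\dd\cE}{\dd t}+c\,\frac{h\,(V^n)^2}{\cE}\leq C\cE+C\,\frac h\ell\,V^n .
\end{equation}
The last term is the consistency error, and the dissipation on the left absorbs it when $\ell\sim\sqrt{hT}$. Since $\cE(0)\leq C\ell|u_0|_{BV}$, this yields \eqref{goal}. The same functional with $z(1-z)$ in place of $S$ appears in Perthame's uniqueness proof \cite{Per}; see also \cite{CP} for the use of parabolic dissipation in that argument. The singularity of $S''$ is what produces the factor $1/\cE$ in \eqref{idea}.

We then show that \eqref{goal} cannot be improved, even for the Lax--Friedrichs scheme and constant advection. For $d=2$, the variation at time $1$ can tend to infinity on small distortions of the square grid (Theorem \ref{two}). For $d\geq3$ and any $p>2$, it can be unbounded in $L^p(0,1)$ (Theorem \ref{three}). Thus, for $d\geq 3$, this scheme is stable in $L^p(0,T;BV)$ on all quasi-uniform families of meshes if and only if $p\leq2$.

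Section 2 describes the schemes. Section 3 contains the energy estimate and the proof of \eqref{goal}. The two counterexamples are constructed in Section 4.

\section{Preliminaries and framework}
Let $I$ be a compact interval containing $0$. Let $u_0\in L^1(\R^d)$ take values in $I$ and have finite total variation $|u_0|_{BV}$.

\begin{assumption}\label{Aflux}
We have $f(t,x,w)=\int_0^wa(t,x,\xi)\dd\xi$ for $w\in I$. The field $a$ is Borel measurable and, for some $\Lambda>0$ and $L\geq0$,
\[
|a|\leq\Lambda,\qquad {\rm div}_x\,a=0,\qquad |a(t,x,\xi)-a(t,y,\xi)|\leq L|x-y|.
\]
\end{assumption}

Every Lipschitz flux $f(u)$ is covered, with $L=0$, after subtracting $f(0)$.

A mesh is a locally finite partition of $\R^d$ into bounded Lipschitz polyhedra $K$. Each $\partial K$ consists of finitely many flat faces $\sigma=K|K'$, each shared with one neighbour $K'$. The outward unit normal is ${\bf n}_{K\sigma}$.

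\begin{assumption}\label{Amesh}
There are $h>0$ and $\kappa\geq1$ such that ${\rm diam}\,K\leq h$ and $h|\partial K|\leq\kappa|K|$ for all $K$.
\end{assumption}

The isoperimetric inequality then gives $|K|\geq c(d,\kappa)h^d$, so this is the usual mesh condition of \cite{Cha,EGH}. A piecewise constant function $w$ satisfies
\begin{equation}\label{inverse}
|w|_{BV}=\sum_{\sigma=K|K'}|\sigma||w_K-w_{K'}|\leq\frac\kappa h\|w\|_{L^1}.
\end{equation}

Put $t_n=n\tau$. Let $a^n$ be the mean of $a$ over $(t_n,t_{n+1})$, let $a^n_{K\sigma}(\xi)$ be the mean of $a^n\cdot{\bf n}_{K\sigma}$ over $\sigma$, and set $f^n_{K\sigma}(w)=\int_0^wa^n_{K\sigma}\dd\xi$. The finite volume scheme reads
\begin{equation}\label{scheme}
u_K^{n+1}=u_K^n-\frac{\tau}{|K|}\sum_{\sigma=K|K'}|\sigma|\,g^n_{K\sigma}(v_K,v_{K'}),\qquad u^0_K=\frac1{|K|}\int_Ku_0\,\dd x,
\end{equation}
where $v=u^n$ for the explicit scheme and $v=u^{n+1}$ for the implicit scheme.

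\begin{assumption}\label{Anum}
We have $g^n_{K\sigma}(w,w')=-g^n_{K'\sigma}(w',w)$ and $g^n_{K\sigma}(w,w)=f^n_{K\sigma}(w)$. For $w>w'$ in $I$,
\[
g^n_{K\sigma}(w,w')\geq\max_{[w',w]}f^n_{K\sigma},\qquad
\frac{2g^n_{K\sigma}(w,w')-f^n_{K\sigma}(w)-f^n_{K\sigma}(w')}{w-w'}\leq\Lambda .
\]
\end{assumption}

The first inequality is the E-condition of \cite{Osh}. The quotient, evaluated at $(v_K,v_{K'})$, is the numerical viscosity $Q^n_\sigma\in[0,\Lambda]$. It does not depend on the orientation of $\sigma$, and we set $Q_\sigma^n=\Lambda$ if $v_K=v_{K'}$. All uniformly Lipschitz monotone fluxes are admissible once $\Lambda$ is large enough. The Lax--Friedrichs flux is the one with $Q_\sigma^n\equiv\Lambda$. For both schemes we define
\[
V^n=\sum_{\sigma=K|K'}|\sigma|\,Q^n_\sigma\,|v_K-v_{K'}|.
\]

\begin{assumption}\label{Astep}
With $\bar h=h+\Lambda\tau$, we have $L\bar h\leq\Lambda$. For the explicit scheme there is $\zeta\in(0,1)$ with $\tau\Lambda|\partial K|\leq(1-\zeta)|K|$ for all $K$. For the implicit scheme we put $\zeta=1$.
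\end{assumption}

The divergence theorem gives $d|K|\leq h|\partial K|$, so $\bar h\leq2h$ in the explicit case. In Sections 2 and 3, the positive constants $c,C,C_0,C_*$ depend only on $d$, $\kappa$ and $\zeta$.

Following \cite{Tad,CCL}, introduce
\[
v_{K\sigma}=v_K-\Lambda^{-1}\big(g^n_{K\sigma}(v_K,v_{K'})-f^n_{K\sigma}(v_K)\big),\qquad \theta_{K\sigma}=\tau\Lambda|\sigma|/|K|.
\]
Since $\sum_{\sigma\subset\partial K}|\sigma|f^n_{K\sigma}=0$, the scheme takes the form
\begin{equation}\label{convex}
u_K^{n+1}-u_K^n=\sum_{\sigma\subset\partial K}\theta_{K\sigma}(v_{K\sigma}-v_K).
\end{equation}
Write $\chi_w(\xi)=\one_{\{\xi<w\}}$. The next lemma is the standard entropy inequality at a face, in kinetic form; compare \cite{MP}.

\begin{lemma}\label{face}
For $\sigma=K|K'$, the state $v_{K\sigma}$ lies between $v_K$ and $v_{K'}$, and
\begin{equation}\label{Vstates}
V^n=\Lambda\sum_K\sum_{\sigma\subset\partial K}|\sigma||v_{K\sigma}-v_K|.
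\end{equation}
For every nondecreasing $\beta:I\to\R$,
\begin{equation}\label{faceineq}
\Lambda\int_I\beta\,(\chi_{v_{K\sigma}}-\chi_{v_K}+\chi_{v_{K'\sigma}}-\chi_{v_{K'}})\dd\xi
\leq\int_I\beta\,a^n_{K\sigma}(\chi_{v_K}-\chi_{v_{K'}})\dd\xi .
\end{equation}
\end{lemma}
\begin{proof}
We may assume $v_{K'}<v_K$. The E-condition gives $v_{K\sigma}\leq v_K$ and $v_{K'\sigma}\geq v_{K'}$. Moreover,
\[
v_{K\sigma}-v_{K'\sigma}=(1-Q_\sigma^n/\Lambda)(v_K-v_{K'})\geq0.
\]
This proves the first two claims.

The right side of \eqref{faceineq} minus the left side equals $\int_{v_{K'}}^{v_K}\beta G'\dd\xi$, where $G(v_{K'})=0$ and
\[
G'=a^n_{K\sigma}-\Lambda\one_{(v_{K'},v_{K'\sigma})}+\Lambda\one_{(v_{K\sigma},v_K)}.
\]
The definition of the states gives $G(v_K)=0$. The function $G$ is nonincreasing on $(v_{K'},v_{K'\sigma})$ and nondecreasing on $(v_{K\sigma},v_K)$. In between it equals $f^n_{K\sigma}(\xi)-g^n_{K\sigma}(v_K,v_{K'})\leq0$. Hence $G\leq0$ and $\int\beta G'\dd\xi=-\int G\,\dd\beta\geq0$.
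\end{proof}

By \eqref{convex} and \eqref{Vstates},
\begin{equation}\label{timevar}
\|u^{n+1}-u^n\|_{L^1}\leq\tau V^n\leq\tau\Lambda|v|_{BV}.
\end{equation}
In the explicit case $u_K^{n+1}$ is a convex combination of values in $I$, so each $u^n$ is $I$-valued and, by \eqref{inverse} and \eqref{timevar}, integrable. In the implicit case, a solution will mean any $I$-valued integrable solution. One exists for uniformly Lipschitz monotone fluxes. Indeed, for large $r$ the explicit step $\mathcal A$ of length $\tau/r$ is nonexpansive in $L^1$ by \cite{CT}, and $u^{n+1}$ is the fixed point of $w\mapsto(u^n+r\mathcal Aw)/(1+r)$.

Finally, bounding $|u_K^0-u^0_{K'}|$ by the mean of $|u_0(x)-u_0(y)|$ over $K\times K'$ gives
\begin{equation}\label{proj}
|u^0|_{BV}\leq Ch^{-d-1}\int_{|z|\leq2h}\|u_0(\cdot+z)-u_0\|_{L^1}\dd z\leq C|u_0|_{BV}.
\end{equation}

\section{Uniform boundedness of the total variation}
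Assumptions \ref{Aflux}--\ref{Astep} hold throughout this section. The symbol $\iint$ denotes integration over $\R^d\times I$, and $\|\cdot\|$ is the corresponding $L^1$ norm.

Fix $\ell\geq h$. Let $\rho(x)=c_d\ell^{-d}e^{-|x|/\ell}$ have integral one, so that $|\nabla\rho|\leq\rho/\ell$. The functions $\rho_K=\rho*\one_K$ sum to one. For $t=t_n+s\tau$ with $s\in[0,1]$, set
\[
\chi=(1-s)\chi_{u^n}+s\chi_{u^{n+1}},\qquad F=\rho*\chi,\qquad W=F(1-F),\qquad \cE(t)=\iint S(F),
\]
where the convolution is in space. Both $F-\one_{\{\xi<0\}}$ and $W$ are integrable. From $W\leq1/4$ and $|\chi-F|\leq\chi(1-F)+(1-\chi)F$ we get
\begin{equation}\label{basic}
W\leq W\log\frac1W\leq S(F),\qquad \int\rho(x-y)|\chi(y,\xi)-F(x,\xi)|\dd y\leq2W(x,\xi).
\end{equation}

\subsection{Properties of the energy}
We first bound the energy by the variation.

\begin{lemma}\label{init}
We have $\cE(t_n)\leq C\ell|u^n|_{BV}$, and $\cE$ is bounded on bounded time intervals.
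\end{lemma}
\begin{proof}
By the coarea formula and scaling, the first claim follows if we prove $\int S(\rho*\one_E)\dd x\leq C\,{\rm Per}(E)$ for $\ell=1$. For $j\in\mathbb Z^d$ put
\[
B_j=j+(-1,2)^d,\qquad \mu_j=\min\{|B_j\cap E|,|B_j\setminus E|\},
\]
and let $\gamma=1-\frac1{2d}$. As $\mu_j\leq3^d$, the relative isoperimetric inequality yields $\mu_j^\gamma\leq C\,{\rm Per}(E;B_j)$. We claim that, for $x\in i+[0,1)^d$,
\begin{equation}\label{local}
\min\{\rho*\one_E,\,1-\rho*\one_E\}(x)\leq C\sum_je^{-|j-i|_\infty/2}\mu_j .
\end{equation}

Call $j$ light if $\mu_j=|B_j\cap E|$. The claim is symmetric in $E$ and its complement, so we may assume that $i$ is light. Let $r\leq\infty$ be the least distance $|j-i|_\infty$ to an index that is not light. Then
\[
\rho*\one_E(x)\leq C\sum_{|j-i|_\infty<r}e^{-|j-i|_\infty}\mu_j+Ce^{-r/2}.
\]
If $r<\infty$, some index $j$ at distance $r$ is not light and is adjacent to a light index $j'$ at distance $r-1$. The set $B_j\cap B_{j'}$ contains a unit cube, so $\mu_j+\mu_{j'}\geq1$. This proves \eqref{local}. Now use $S(z)\leq C\min\{z,1-z\}^\gamma$ and the subadditivity of $z\mapsto z^\gamma$, and sum over $i$.

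For $z$ between $z_0,z_1\in[0,1]$ we have $S(z)\leq2(S(z_0)+S(z_1)+|z_1-z_0|)$. This follows from monotonicity if $z_0$ and $z_1$ lie on the same side of $1/2$. Otherwise the right side exceeds $\log2$. Together with \eqref{inverse}, it gives the second claim.
\end{proof}

The local variations in space and time during step $n$ are measured by
\begin{gather*}
p_K=\frac{h}{\kappa|K|}\sum_{\sigma\subset\partial K}|\sigma||\chi_{v_{K\sigma}}-\chi_{v_K}|,\qquad q_K=|\chi_{u_K^{n+1}}-\chi_{u_K^n}|,\\
P^n=\sum_K\rho_Kp_K,\qquad Z^n=\sum_K\rho_Kq_K.
\end{gather*}
Note that $0\leq p_K,q_K\leq1$. By \eqref{Vstates},
\begin{equation}\label{PV}
\|P^n\|=\frac{h}{\kappa\Lambda}V^n.
\end{equation}
Let $\bar\cE^n$ denote the mean of $\cE$ over $(t_n,t_{n+1})$.

\begin{lemma}\label{rough}
For $t\in[t_n,t_{n+1}]$,
\[
h|v|_{BV}\leq C\big(\|Z^n\|+\cE(t)\big),\qquad \|P^n\|+\|Z^n\|\leq C\bar\cE^n .
\]
\end{lemma}
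\begin{proof}
For $\sigma=K|K'$ let $\rho_\sigma=\min\{\rho_K/|K|,\rho_{K'}/|K'|\}$. Points of $K$ and $K'$ are at most $2\ell$ apart, so $\int\rho_\sigma\dd x\geq e^{-2}$. Multiply
\[
|\chi_{v_K}-\chi_{v_{K'}}|\leq|\chi_{v_K}-F(x,\xi)|+|\chi_{v_{K'}}-F(x,\xi)|
\]
by $h|\sigma|\rho_\sigma(x)$, sum over $\sigma$ and integrate. Since $|\chi_v-\chi|\leq q_K$ on $K$, \eqref{basic} gives
\[
e^{-2}h|v|_{BV}\leq\kappa\iint\sum_K\rho_K|\chi_{v_K}-F|\leq\kappa\big(\|Z^n\|+2\|W\|\big).
\]
This is the first estimate.

By Jensen's inequality, $W\geq\rho*(\chi(1-\chi))=s(1-s)Z^n$. Hence $\|Z^n\|\leq6\bar\cE^n$. Finally $\|P^n\|\leq h|v|_{BV}$, and it remains to average the first estimate over the step.
\end{proof}

Because $S'$ is unbounded, we regularize it. For $\delta>0$ define $S_\delta$ by
\[
S_\delta''(z)=-\frac1{\delta+z(1-z)},\qquad S_\delta(0)=S_\delta(1)=0 .
\]
Then $S_\delta\uparrow S$ as $\delta\downarrow0$. Put
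\[
\cE_\delta=\iint S_\delta(F),\qquad\phi=S_\delta'(F),\qquad\psi=\rho*\phi.
\]
The functions $\phi$ and $\psi$ are bounded and nondecreasing in $\xi\in\R$. Writing $\nabla F(x)=\int\nabla\rho(x-y)(\chi(y)-F(x))\dd y$, we obtain $|\nabla F|\leq2W/\ell$ from \eqref{basic}. Therefore
\begin{equation}\label{grad}
|\nabla\phi|\leq\frac2\ell\,\frac W{\delta+W}\leq\frac2\ell,\qquad|\nabla\psi|\leq\frac2\ell,
\end{equation}
and both gradients are integrable. The following lemma expresses the skew-adjointness of the transport operator.

\begin{lemma}\label{skew}
We have $\big|\iint\chi\,a^n\cdot\nabla\psi\big|\leq CL\,\cE(t)$.
\end{lemma}
\begin{proof}
The integral equals $\iint\nabla\phi\cdot\rho*(a^n\chi)$. Let $\Psi'(z)=zS_\delta''(z)$, so that $F\nabla\phi=\nabla\Psi(F)$. For almost every $\xi$, the function $\Psi(F)-\Psi(\one_{\{\xi<0\}})$ belongs to $W^{1,1}(\R^d)$. The field $\rho*a^n$ is bounded and divergence free, so $\iint F\nabla\phi\cdot(\rho*a^n)=0$. Subtracting this, and using $\rho*\chi=F$, the integral becomes
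\[
\iint\nabla\phi(x,\xi)\cdot\int\rho(x-y)\big(a^n(y,\xi)-a^n(x,\xi)\big)\big(\chi(y,\xi)-F(x,\xi)\big)\dd y .
\]
The inner integral vanishes if $W=0$. Otherwise split it at $|x-y|=r:=2\ell\log(1/W)$. By \eqref{basic}, its modulus is at most
\[
2LrW+CL\ell e^{-r/(2\ell)}\leq CL\ell\,S(F).
\]
The claim follows from \eqref{grad}.
\end{proof}

\subsection{The energy estimate}
For $\delta\geq0$ and $t=t_n+s\tau$, define, with $0/0=0$,
\[
\cD_\delta(t)=s\iint\Big(\frac\Lambda h\,\frac{(P^n)^2}{\delta+W+P^n}+\frac1\tau\,\frac{(Z^n)^2}{\delta+W+Z^n}\Big),
\qquad X^n=\frac\Lambda\ell\big(\|P^n\|+\|Z^n\|\big).
\]

\begin{proposition}\label{energy}
For $\delta>0$ and $t\in(t_n,t_{n+1})$,
\[
\cE_\delta'(t)+\frac\zeta{32}\cD_\delta(t)\leq C_0L\,\cE(t)+C_0X^n .
\]
\end{proposition}
\begin{proof}
{\em Step 1: Kinetic form of the scheme.}
Let $\gamma_K=1-\sum_\sigma\theta_{K\sigma}$ in the explicit case and $\gamma_K=1$ in the implicit case, so that $\gamma_K\geq\zeta$. In both cases,
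\begin{equation}\label{kin}
\chi_{u_K^{n+1}}-\chi_{u_K^n}=\sum_\sigma\theta_{K\sigma}(\chi_{v_{K\sigma}}-\chi_{v_K})-m_K,
\end{equation}
where
\[
m_K=\gamma_K(\chi_{u_K^n}-\chi_{u_K^{n+1}})+\sum_\sigma\theta_{K\sigma}(\chi_{v_{K\sigma}}-\chi_{u_K^{n+1}}).
\]
By \eqref{convex}, $\int_Im_K\dd\xi=0$. Every term of $m_K(\xi)$ is zero or has the sign of $\xi-u_K^{n+1}$. It follows that
\begin{equation}\label{mlow}
|m_K|\geq\frac\zeta2\Big(q_K+\frac{\tau\Lambda\kappa}{h}p_K\Big).
\end{equation}
Indeed, $|m_K|$ equals the bracket in the implicit case, and also in the explicit case where $q_K=0$. In the remaining case $|m_K|\geq\zeta$ and the bracket is at most $2$.

Let $\psi_K$ and $\psi_\sigma$ be the means of $\psi$ over $K$ and $\sigma$. Since $\tau\cE_\delta'=\iint\psi\,(\chi_{u^{n+1}}-\chi_{u^n})$, identity \eqref{kin} gives $\cE_\delta'=J_1-J_2$, where
\[
J_1=\Lambda\sum_K\sum_{\sigma\subset\partial K}|\sigma|\int_I\psi_K(\chi_{v_{K\sigma}}-\chi_{v_K})\dd\xi,\qquad
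J_2=\frac1\tau\iint\sum_K\rho_K\,\phi\,m_K .
\]
All sums converge absolutely, because $\phi$ is bounded and $u^n,u^{n+1}$ are integrable.

{\em Step 2: The consistency error.}
By \eqref{grad} and \eqref{Vstates}, replacing $\psi_K$ by $\psi_\sigma$ changes $J_1$ by at most $2hV^n/\ell$. Applying \eqref{faceineq} with $\beta=\psi_\sigma$, we get
\[
J_1\leq\frac{2h}\ell V^n+\sum_{\sigma=K|K'}|\sigma|\int_I\psi_\sigma a^n_{K\sigma}(\chi_{v_K}-\chi_{v_{K'}})\dd\xi .
\]
For almost every $\xi$, $\psi$ differs from a constant by a function in $W^{1,1}$, so $\int a^n\cdot\nabla\psi\,\dd x=0$. We may therefore replace $\chi_v$ by $\chi_v-\one_{\{\xi<0\}}$ and apply the divergence theorem in each cell to obtain
\[
\iint\chi_v\,a^n\cdot\nabla\psi=\sum_{\sigma=K|K'}\int_I(\chi_{v_K}-\chi_{v_{K'}})\Big(\int_\sigma\psi\,a^n\cdot{\bf n}_{K\sigma}\Big)\dd\xi .
\]
On each face,
\[
\Big||\sigma|\psi_\sigma a^n_{K\sigma}-\int_\sigma\psi\,a^n\cdot{\bf n}_{K\sigma}\Big|
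=\Big|\int_\sigma(\psi_\sigma-\psi)(a^n\cdot{\bf n}_{K\sigma}-a^n_{K\sigma})\Big|\leq\frac{2Lh^2}\ell|\sigma|.
\]
Also $\|\chi_v-\chi\|\leq\|Z^n\|$. Consequently,
\[
J_1\leq\frac{2h}{\ell}V^n+\frac{2Lh^2}\ell|v|_{BV}+\frac{2\Lambda}\ell\|Z^n\|+\iint\chi\,a^n\cdot\nabla\psi .
\]
Using \eqref{PV}, Lemmas \ref{rough} and \ref{skew}, $Lh\leq\Lambda$ and $h\leq\ell$, we find $J_1\leq C_0L\cE+C_0X^n$.

{\em Step 3: The dissipation.}
Fix $x$, and let $c_K$ be the average of the two one-sided limits of $\phi(x,\cdot)$ at $u_K^{n+1}$. The zero mean and the sign of $m_K$ give
\begin{equation}\label{sign}
\int_I\phi\,m_K\dd\xi=\int_I|\phi-c_K||m_K|\dd\xi .
\end{equation}
Fix $\xi$ different from all the values $u_K^{n+1}$. Let $r_K$ be the sum of $\rho_{K''}(x)$ over all cells $K''$ for which $u^{n+1}_{K''}$ lies in the closed interval with endpoints $\xi$ and $u_K^{n+1}$.

The function $F(x,\cdot)$ is the sum of $s\sum_{K''}\rho_{K''}\chi_{u^{n+1}_{K''}}$ and a nonincreasing function. Hence its one-sided limit at $u_K^{n+1}$, taken from the side away from $\xi$, differs from $F(x,\xi)$ by at least $sr_K$. Since $z(1-z)$ is $1$-Lipschitz,
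\[
|S_\delta'(z)-S_\delta'(F)|\geq\frac{|z-F|}{\delta+W+|z-F|},\qquad z\in[0,1].
\]
Therefore
\begin{equation}\label{gap}
|\phi(x,\xi)-c_K|\geq\frac s2\,\frac{r_K}{\delta+W+r_K}.
\end{equation}

Now let $0\leq b_K\leq\rho_K(x)$ and $B=\sum_Kb_K$. Take any finite family of cells with $u_K^{n+1}>\xi$ and $r_K<B/4$. The sum of $\rho_K(x)$ over this family is at most $r_K$ for the member with the largest value, and so is less than $B/4$. The same holds below $\xi$. Thus the cells with $r_K\geq B/4$ carry at least half of $B$, and
\begin{equation}\label{rank}
\sum_Kb_K\frac{r_K}{\delta+W+r_K}\geq\frac{B^2}{8(\delta+W+B)}.
\end{equation}
Insert \eqref{mlow} and \eqref{gap} into \eqref{sign}, and use \eqref{rank} with $b_K=\rho_Kp_K$ and with $b_K=\rho_Kq_K$. Since $\kappa\geq1$, this gives $J_2\geq\zeta\cD_\delta/32$.
\end{proof}

\subsection{Mean-square bound in time}
We can now prove the main result.

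\begin{theorem}\label{main}
Let Assumptions \ref{Aflux}--\ref{Astep} hold, and let $T=N\tau\geq h/\Lambda$. Every solution of the explicit or implicit scheme \eqref{scheme} satisfies
\begin{equation}\label{mainineq}
\Big(\frac1T\sum_{n=0}^{N-1}\tau\,(V^n)^2\Big)^{1/2}\leq Ce^{CLT}\Big(1+\frac{\Lambda\tau}h\Big)^{1/2}\Lambda\,|u_0|_{BV},
\end{equation}
where $C$ depends only on $d$, $\kappa$ and $\zeta$.
\end{theorem}
\begin{proof}
Put $\Gamma=C_0L+1/T$. Multiply the inequality of Proposition \ref{energy} by $e^{-\Gamma t}$, integrate, and let $\delta\downarrow0$. By monotone convergence and the boundedness of $\cE$, for $t\leq T$,
\begin{equation}\label{weighted}
e^{-\Gamma t}\cE(t)+\int_0^te^{-\Gamma r}\Big(\frac{\cE(r)}T+\frac\zeta{32}\cD_0(r)\Big)\dd r
\leq\cE(0)+C_0\sum_{n<N}\tau e^{-\Gamma t_n}X^n .
\end{equation}
The right side is finite.

Let $\bar\cD^n$ be the mean of $\cD_0$ over $(t_n,t_{n+1})$. For $B=P^n$ or $B=Z^n$, the Cauchy--Schwarz inequality gives
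\[
\frac49\|B\|^2=\Big(\int_0^1\!\!\iint\sqrt s\,B\,\dd s\Big)^2\leq\int_0^1\!\!\iint\frac{sB^2}{W+B}\,\dd s\ \int_0^1\!\!\iint(W+B)\,\dd s .
\]
By \eqref{basic} and Lemma \ref{rough}, the last factor is at most $C\bar\cE^n$. Hence
\begin{equation}\label{coercive}
\frac\Lambda h\|P^n\|^2+\frac1\tau\|Z^n\|^2\leq C\,\bar\cD^n\bar\cE^n .
\end{equation}

Choose $\ell=C_*(\Lambda\bar hT)^{1/2}$ with $C_*\geq1$, so that $\ell\geq h$. Both $\Lambda/h$ and $1/\tau$ are at least $\Lambda/\bar h$. Thus \eqref{coercive} implies
\[
X^n\leq\frac{C(\Lambda\bar h)^{1/2}}{\ell}(\bar\cD^n\bar\cE^n)^{1/2}\leq\frac C{C_*}\Big(\bar\cD^n+\frac{\bar\cE^n}T\Big).
\]
Since $\Gamma\tau\leq C_0+1$, the weight $e^{-\Gamma r}$ changes by a bounded factor over a step. If $C_*$ is large enough, the sum in \eqref{weighted} is therefore absorbed by the integral at $t=T$. We obtain
\[
\sum_{n<N}\tau e^{-\Gamma t_n}\big(\bar\cD^n+X^n\big)\leq C\cE(0).
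\]
Returning to \eqref{weighted}, we also get $\sup_{t\leq T}\cE(t)\leq Ce^{\Gamma T}\cE(0)$. Sum \eqref{coercive} over $n$, and use \eqref{PV}, Lemma \ref{init} and \eqref{proj}:
\[
\frac h\Lambda\sum_{n<N}\tau(V^n)^2\leq Ce^{2\Gamma T}\cE(0)^2\leq Ce^{2C_0LT}\Lambda\bar hT\,|u_0|_{BV}^2 .
\]
This is \eqref{mainineq}.
\end{proof}

By \eqref{timevar}, the same bound holds for $\|u^{n+1}-u^n\|_{L^1}/\tau$.

\begin{corollary}\label{LF}
Under the hypotheses of Theorem \ref{main}, the explicit Lax--Friedrichs scheme satisfies
\[
\Big(\frac1T\sum_{n<N}\tau|u^n|_{BV}^2\Big)^{1/2}\leq Ce^{CLT}|u_0|_{BV}.
\]
If $f$ does not depend on $t$, then also $\max_{n\leq N}|u^n|_{BV}\leq Ce^{CLT}(\Lambda T/h)^{1/3}|u_0|_{BV}$.
\end{corollary}
\begin{proof}
Here $V^n=\Lambda|u^n|_{BV}$, which gives the first bound. The scheme is conservative and order preserving, hence nonexpansive in $L^1$ \cite{CT}. If $f$ is independent of $t$, then $\|u^{n+1}-u^n\|_{L^1}\leq\|u^1-u^0\|_{L^1}\leq C\tau\Lambda|u_0|_{BV}$. By \eqref{inverse},
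\[
|u^n|_{BV}\leq|u^{n+j}|_{BV}+Cj\tau\Lambda h^{-1}|u_0|_{BV}.
\]
Average over $0\leq j<\lceil T^{1/3}(h/\Lambda)^{2/3}/\tau\rceil$ and apply the first bound on $[0,2T]$.
\end{proof}

\begin{remark}
Theorem \ref{main} bounds the unweighted variation whenever $Q^n_\sigma\geq Q_*>0$. This holds for every E-flux if each $a^n_{K\sigma}$ has constant sign and modulus at least $Q_*$. In general the weight cannot be removed: the upwind scheme does not couple cells across faces parallel to the flow, and its unweighted variation can blow up \cite{Des}.
\end{remark}

\section{Sharpness of the integrability in time}
In this section $f(u)=u{\bf e}_1$, and we use the explicit Lax--Friedrichs scheme with $\Lambda=1$:
\begin{equation}\label{linear}
g_{K\sigma}(w,w')=\tfrac12(w+w')\,{\bf e}_1\cdot{\bf n}_{K\sigma}+\tfrac12(w-w').
\end{equation}
Every face has viscosity $1$, so the degeneracy in the preceding remark is absent. For a large integer $R$ we put
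\[
\varepsilon=1/R,\qquad\eta=\varepsilon^2,\qquad\tau=\lambda\eta,\qquad N=1/\tau,
\]
where $1/\lambda$ is a fixed integer. The cells will have size of order $\eta$, and their shapes will oscillate on the diffusive scale $\varepsilon$.

\subsection{Unboundedness at a fixed time in two dimensions}

\begin{theorem}\label{two}
Let $d=2$ and $0<b\leq1/2$. There are a square, with characteristic function $u_0$, and a sequence of conforming meshes with $h\to0$ that have the following properties. The cells are trapezoids with two horizontal sides, and their other sides satisfy $|\dd x_1/\dd x_2|\leq b$. Assumptions \ref{Amesh} and \ref{Astep} hold with $\kappa=9$, $\zeta=1/2$ and a fixed ratio $\tau/h$. The solutions of \eqref{scheme}, \eqref{linear} satisfy $|u^N|_{BV}\to\infty$ at time $t_N=1$.
\end{theorem}
\begin{proof}
{\em Step 1: The mesh.}
Fix a nonzero $\vartheta\in C_c^\infty((1,2);[0,1])$ and an integer $k\geq1$. Set
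\[
\beta(t,y)=b\sum_{l=1}^k\vartheta\big(4^l(1-t)\big)\cos(2\pi2^ly),\qquad\gamma(t,y)=\int_0^y\beta(t,r)\dd r .
\]
The terms have disjoint supports in $t$, contained in $(0,1)$. Hence $|\beta|\leq b$. Both functions are $1$-periodic in $y$.

Move the vertex $(i\eta,j\eta)$ of the square grid to $(i\eta+\varepsilon\gamma(i\eta,j\varepsilon),j\eta)$. The cell $K_{ij}$ has height $\eta$ and horizontal sides of length $\eta(1+O(\varepsilon))$. Its left side has slope
\[
\beta_{ij}=\varepsilon^{-1}\int_{j\varepsilon}^{(j+1)\varepsilon}\beta(i\eta,y)\dd y .
\]
Here $O(\cdot)$ may depend on $k$. For large $R$, the assumptions hold with $h=2\eta$, $\kappa=9$, $\zeta=1/2$ and any $\lambda\leq1/10$.

We use the convergence theorem of \cite{Cha}: on meshes satisfying Assumption \ref{Amesh}, an explicit scheme with a monotone Lipschitz flux converges to the entropy solution in $L^1_{\rm loc}([0,\infty)\times\R^d)$, provided $\tau/h$ is below a threshold depending on the flux and on $\kappa$. We fix $\lambda$ accordingly, independently of $k$.

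Let $D=1+1/\lambda$, and let $u_0$ be the characteristic function of $(-4D,0)\times(-2D,2D)$. Information travels one cell per step. So in $\Omega=(-D,D)\times(0,1)$, and for $n\leq N$, the solution coincides with the one starting from $\one_{\{x_1<0\}}$. We work with the latter. It is $R$-periodic in $j$, equals $1$ near $x_1=-D$, and vanishes near $x_1=D$.

{\em Step 2: The position of the front.}
Define
\[
G_j^n=\frac1\eta\int_{j\eta}^{(j+1)\eta}\!\!\int_{-D}^Du^n\,\dd x_1\dd x_2,\qquad b_j^n=\sum_i(\beta_{i+1,j}-\beta_{ij})u^n_{K_{ij}} .
\]
The traces of $u^n$ on the top and bottom of row $j$ have integrals $G_j^n+\eta b_j^n/2$ and $G_j^n-\eta b_j^n/2$ over $(-D,D)$. Sum the scheme over this row. For $w_j^n=(G_j^n-D-t_n)/\varepsilon$ we obtain $w^0_j=0$ and
\begin{equation}\label{front}
\frac{w_j^{n+1}-w_j^n}\tau=\frac{w^n_{j+1}-2w^n_j+w^n_{j-1}}{2\varepsilon^2}-\frac{b^n_{j+1}-b^n_{j-1}}{4\varepsilon}.
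\end{equation}
By Taylor's formula,
\[
b_j^n=\frac1\eta\int_{j\eta}^{(j+1)\eta}\!\!\int_{-D}^D(\partial_t\beta)(x_1,j\varepsilon)\,u^n\,\dd x_1\dd x_2+O(\varepsilon).
\]
With $\one_{\{x_1<t_n\}}$ in place of $u^n$, the first term equals $\beta(t_n,j\varepsilon)$. Periodicity and the convergence theorem give, as $R\to\infty$,
\begin{equation}\label{source}
\sum_{n<N}\tau\sum_{j=0}^{R-1}\varepsilon|b_j^n-\beta(t_n,j\varepsilon)|
\leq C_k\Big(\varepsilon+\sum_{n<N}\tau\|u^n-\one_{\{x_1<t_n\}}\|_{L^1(\Omega)}\Big)\to0 .
\end{equation}

{\em Step 3: The variation of the front.}
For $m\in\mathbb Z$ let $\hat w^n=\varepsilon\sum_{j=0}^{R-1}w_j^ne^{-2\pi\ii mj\varepsilon}$, and define $\hat b^n$ likewise. Then \eqref{front} becomes
\[
\hat w^{n+1}=\Big(1-\frac{2\tau\sin^2(\pi m\varepsilon)}{\varepsilon^2}\Big)\hat w^n-\frac{\ii\tau\sin(2\pi m\varepsilon)}{2\varepsilon}\hat b^n.
\]
Let $\nu_R$ be the measure on $\R/\mathbb Z$ with mass $w_{j+1}^N-w_j^N$ at $j\varepsilon$. Its $m$-th Fourier coefficient is $\varepsilon^{-1}(e^{2\pi\ii m\varepsilon}-1)\hat w^N$. By \eqref{source}, this converges to
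\[
2\pi^2m^2\int_0^1e^{-2\pi^2m^2(1-t)}\hat\beta(t,m)\dd t .
\]
These limits are the Fourier coefficients of
\[
c_1\sum_{l=1}^k\cos(2\pi2^ly),\qquad c_1=2\pi^2b\int e^{-2\pi^2r}\vartheta(r)\dd r>0.
\]
The $L^1$ and $L^2$ norms of lacunary series are equivalent \cite[Chapter V]{Zyg}. Testing with trigonometric polynomials, we find $\liminf_R|\nu_R|(\R/\mathbb Z)\geq c_2\sqrt k$, with $c_2>0$ independent of $k$.

The function $x_2\mapsto\int_{-D}^Du^N\dd x_1$ is affine in each row and equals $G_j^N$ at mid-height. Its variation on $(0,1)$ is at most the variation of $u^N$ in $\Omega$. For the solution with datum $u_0$, it follows that
\[
|u^N|_{BV}\geq\sum_{j=0}^{R^2-2}|G^N_{j+1}-G^N_j|\geq(1-\varepsilon)|\nu_R|(\R/\mathbb Z).
\]
It remains to choose a sufficiently large $R=R_k$ for each $k$.
\end{proof}

\subsection{Optimality of the exponent two}
In three dimensions the solution can be carried through a sequence of different transverse meshes. We use alternating shears of increasing frequency, as in the construction of anomalous dissipation in \cite{DEIJ}, and select their phases by averaging, in the spirit of \cite{Pie}. In our construction the shears act on the mesh, and the velocity is constant.

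Let $M\geq4$ be an integer, $\mathbb T^2=\R^2/\mathbb Z^2$ and $\omega(r)={\rm dist}(r,\mathbb Z)$. Put $m^0=(1,0)$. For odd $j\geq1$ define
\begin{gather*}
\Phi_j(y)=\big(y_1+M^{1-j}\omega(M^jy_2),\,y_2\big),\qquad
\mathcal L_j=\tfrac12\big(\sqrt{1+M^2}\,\partial_{y_1}^2+\partial_{y_2}^2\big),\\
m^j=m^{j-1}+(0,M^j).
\end{gather*}
For even $j$, exchange the roles of the two coordinates. For $z\in\R^2$, the map $\Phi_j^z=\Phi_j+z$ is a bi-Lipschitz bijection of $\mathbb T^2$ that preserves area. With $s_j=M^{1/2-2j}$, set
\[
\mathcal G_j^z\varphi=\big(e^{s_j\mathcal L_j}(\varphi\circ\Phi_j^z)\big)\circ(\Phi^z_j)^{-1}.
\]

\begin{lemma}\label{cascade}
Let $\varphi_0(y)=1+\cos2\pi y_1$. For all sufficiently large $M$, there are $z_1,z_2,\ldots$ such that the functions $\varphi_j=\mathcal G_j^{z_j}\varphi_{j-1}$ satisfy $|\hat\varphi_j(m^j)|\geq\frac12\,4^{-j}$ for every $j$.
\end{lemma}
\begin{proof}
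We argue by induction, and by symmetry we treat only odd $j$. Write $m=m^{j-1}$, $m'=m^j$ and $E_m(y)=e^{2\pi\ii m\cdot y}$. We have $m_1=\alpha M^{j-1}$ with $1\leq\alpha\leq1+2M^{-2}$, and $0\leq m_2\leq2M^{j-2}$.

Let $c_l$ be the Fourier coefficients of $e^{2\pi\ii\alpha\omega}$, so that $\sum_l|c_l|^2=1$. Then
\[
E_m\circ\Phi_j=\sum_lc_lE_{m+(0,lM^j)},\qquad E_{m'}\circ\Phi_j=\sum_lc_{l-1}E_{m+(0,lM^j)}.
\]
It follows that
\[
\langle\mathcal G_j^0E_m,E_{m'}\rangle=\sum_lc_l\overline{c_{l-1}}\,e^{-\mu_l},\qquad
\mu_l=2\pi^2s_j\big(\sqrt{1+M^2}\,m_1^2+(m_2+lM^j)^2\big).
\]
Uniformly in $j$, we have $\mu_0=O(M^{-1/2})$ and $\mu_l\geq M^{1/2}$ for $l\neq0$. For $\alpha=1$, direct integration gives $|c_0|=2/\pi$ and $c_{-1}=1/2$. So $|\langle\mathcal G_j^0E_m,E_{m'}\rangle|\to1/\pi$ as $M\to\infty$, uniformly in $j$. In particular it is at least $1/4$ for large $M$.

Next consider the continuous function
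\[
z\mapsto\langle\mathcal G_j^z\varphi_{j-1},E_{m'}\rangle=\sum_{r\in\mathbb Z^2}\hat\varphi_{j-1}(r)\langle\mathcal G_j^0E_r,E_{m'}\rangle\,e^{2\pi\ii(r-m')\cdot z}.
\]
Its maximum modulus is at least the modulus of each of its Fourier coefficients. Taking $r=m$, we find $z_j$ with $|\hat\varphi_j(m')|\geq|\hat\varphi_{j-1}(m)|/4$.
\end{proof}

\begin{theorem}\label{three}
Let $d\geq3$ and $2<p<\infty$. There are a compactly supported $u_0\in L^\infty\cap BV$ and a sequence of meshes of convex cells, with $h\to0$, such that the solutions of \eqref{scheme}, \eqref{linear} satisfy
\[
\sum_{t_n<1}\tau\,|u^n|_{BV}^p\to\infty .
\]
Along the sequence, Assumptions \ref{Amesh} and \ref{Astep} hold with $\zeta=1/2$ and with fixed values of $\kappa$ and $\tau/h$ depending only on $p$ and $d$.
\end{theorem}
\begin{proof}
We first take $d=3$ and write $x=(x_1,x')$.

{\em Step 1: The mesh.}
Fix $M$ as in Lemma \ref{cascade} with $M^{p-2}>4^p$. Put $T_0=0$ and $T_j=s_1+\dots+s_j\leq1/2$. Fix $k$, and let $R$ be a large multiple of $2M^k$.

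Cut $\R^3$ into the layers $i\eta<x_1<(i+1)\eta$, and let $U$ run through the squares of the grid $\varepsilon\mathbb Z^2$. If $i\eta\in[T_{j-1},T_j)$ for some $1\leq j\leq k$, divide layer $i$ into prisms with cross-sections $\varepsilon\Phi_j^{z_j}(U)$. In all other layers use the cross-sections $\varepsilon U$.

Each $\Phi_j$ is affine on each $U$. Thus every cell is a parallelepiped of volume $\eta^3$, with diameter at most $h=(M+3)\eta$ and surface area at most $(2M+6)\eta^2$. There are hanging nodes on the planes where the transverse mesh changes. The assumptions hold with $\kappa=2(M+3)^2$ and $\lambda=1/(4M+12)$. The mesh is $\varepsilon\mathbb Z^2$-periodic in $x'$.

{\em Step 2: The transverse profile.}
Let $\tilde u^n$ be the solution with datum $\tilde u_0=\one_{(0,\varepsilon)}(x_1)\varphi_0(x'/\varepsilon)$, and put
\[
\varphi^n_R(y)=\varepsilon^{-1}\int_\R\tilde u^n(x_1,\varepsilon y)\dd x_1,\qquad y\in\mathbb T^2 .
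\]
We claim that, for $t>T_k$ and $R\to\infty$,
\begin{equation}\label{limit}
\varphi_R^{\lfloor t/\tau\rfloor}\rightharpoonup e^{(t-T_k)\Delta/2}\varphi_k\quad\text{weakly as probability measures on }\mathbb T^2 .
\end{equation}

As in \cite{DL}, we associate a Markov chain with the scheme. It jumps across a face $\sigma$ of $K$ with probability $\tau|\sigma|(1+{\bf e}_1\cdot{\bf n}_{K\sigma})/(2|K|)$. The scheme is the forward equation of this chain, taken modulo the periods. Choose a point uniformly in the cell occupied at step $n$, and let $Y_n=x'/\varepsilon$. When the initial law is proportional to $\tilde u^0$, the density of $Y_n$ is $\varphi_R^n$. The law of $Y_0$ tends to $\varphi_0\,\dd y$.

The layer index starts in $[0,R)$. At each step it increases by one with probability $\lambda$, whatever the past, and otherwise stays fixed. Let $n_j$ be the first step at which $i\eta\geq T_j$. By the law of large numbers, $\tau n_j\to T_j$ in probability.

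Let $j$ be odd. From step $n_{j-1}$ until just before step $n_j$, the square $U$ labelling the current cell follows a random walk on $\varepsilon\mathbb Z^2$. Each of the steps $\pm(\varepsilon,0)$ has probability $\lambda\sqrt{1+M^2}/2$, and each of the steps $\pm(0,\varepsilon)$ has probability $\lambda/2$. By the strong Markov property, the increments of this walk are independent of the history up to $n_{j-1}$. Since $\tau=\lambda\varepsilon^2$, Donsker's theorem shows that the walk converges to the diffusion with generator $\mathcal L_j$. It runs for a time that tends to $s_j$ in probability. At step $n_j$ the chain enters a cell whose cross-section overlaps the previous one, so $Y$ changes by $O(M\varepsilon)$. Even $j$ is treated in the same way.

The maps $\Phi_j^{z_j}$ are bi-Lipschitz and preserve area. By induction, the law of $Y_{n_j}$ therefore tends to $\varphi_j\,\dd y$. After step $n_k$, the same argument applies with the identity map and the generator $\Delta/2$. This proves \eqref{limit}.

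{\em Step 3: The lower bound.}
Let $D=h/\tau+3$, which depends only on $M$, and put $u_0^R=\tilde u_0\one_{\{|x'|_\infty<D\}}$. Then
\[
\|u_0^R\|_{L^\infty}+|u_0^R|_{BV}\leq C_M
\]
uniformly in $k$ and $R$. By the finite speed of propagation, the corresponding solution $u^n$ equals $\tilde u^n$ for $|x'|_\infty<2$ and $n\leq N$. Integrating in $x_1$ and counting $R^2$ periods, we get
\[
|u^n|_{BV}\geq|\varphi_R^n|_{BV(\mathbb T^2)}\geq|m^k|\,|\hat\varphi^n_R(m^k)|.
\]
We have $M^k\leq|m^k|\leq2M^k$. For $0<t-T_k<M^{-2k}$, Lemma \ref{cascade} and \eqref{limit} yield
\[
\liminf_{R\to\infty}|u^{\lfloor t/\tau\rfloor}|_{BV}\geq c_3(M/4)^k,\qquad c_3=\tfrac12e^{-8\pi^2}.
\]
By Fatou's lemma,
\[
\liminf_{R\to\infty}\sum_{n<N}\tau|u^n|_{BV}^p\geq c_3^p\,(4^{-p}M^{p-2})^k,
\]
and the right side tends to infinity with $k$.

Choose a sufficiently large $R=R_k$ for each $k$. Consider the Banach space of functions in $L^\infty\cap BV$ supported in $[0,1]\times[-D,D]^2$. Since the scheme is linear, each mesh defines a continuous seminorm $u_0\mapsto(\sum_{n<N}\tau|u^n|^p_{BV})^{1/p}$ on this space. We have shown that these seminorms are not uniformly bounded on the unit ball. The Banach--Steinhaus theorem provides a single $u_0$ for which they tend to infinity along a subsequence.

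For $d>3$, take the product with uniform grids of size $\eta$ in the remaining variables, and adjust $h$, $\kappa$ and $\lambda$. Extend the datum as a constant in these variables and cut it off at distance $D$. Near the origin the solution does not depend on them, and the argument is unchanged.
\end{proof}

\section{Conclusions}
On quasi-uniform unstructured meshes, the factor $h^{-1/2}$ in \eqref{weak} can be removed for every E-scheme and every Lipschitz flux, and the weighted variation is even square integrable in time. The bound at each fixed time that holds on Cartesian grids is false on general meshes, also when the viscosity is uniformly positive. For $d\geq3$, the exponent $2$ is the largest one valid for all mesh regularity constants.

Our results do not decide the range $2<p<\infty$ when $d=2$, nor whether the exponent $1/3$ in Corollary \ref{LF} is optimal. Bounded domains and graded meshes are not treated here.

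\end{document}
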